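\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\can}{\mathrm{can}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\win}{\mathrm{win}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inv}{^{-1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title{The Burnside problem for odd exponents at least 315}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the free Burnside group $B(m,n)$ is infinite for all $m\geq 2$ and all odd $n\geq 315$. Following Atkarskaya, Rips and Tent, we build canonical forms by induction on the nesting depth of relators. We describe words by their projections to periodic lines, and we choose sides of relators by a rule whose thresholds are centred at $n/2$. Four induction hypotheses suffice, and the proof is self-contained. The result improves their bound $557$ and its most recent refinement, $377$.
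\end{abstract}
\maketitle

\section{Introduction}

A question raised by Burnside in 1902 \cite{Bu} asks for which $m$ and $n$ the group
\[
B(m,n)=F_m/\langle\langle\, w^n : w\in F_m\,\rangle\rangle
\]
is finite, where $F_m$ is free of rank $m$. It is finite for $n=2,3,4,6$, by theorems of Burnside, Sanov and M.~Hall. For $m\geq2$, Novikov and Adian \cite{NA} showed that it is infinite for odd $n\geq 4381$, and Adian \cite{Ad} reached odd $n\geq 665$. Other proofs, for larger odd exponents, are due to Ol'shanskii \cite{Ol}, to Delzant and Gromov \cite{DG}, and to Lysenok \cite{Ly2}. Large even exponents were settled by Ivanov \cite{Iv} and Lysenok \cite{Ly1}.

Atkarskaya, Rips and Tent \cite{ART} introduced a new construction of canonical forms and obtained odd $n\geq 557$. Their method depends on a nesting constant $\tau=15$ and needs $n>36\tau+16$. Judin and Rocca \cite{JR} sharpened the estimates and obtained $491$. Matveeva, Miasnikov and Stepanov \cite{MMS} repaired several steps of \cite{ART} and lowered $\tau$ to $12$, which gives $449$. The continuation \cite{MM} of that work reaches $413$ and $377$. Earlier, Adian \cite{Ad2} had outlined a modification of the Novikov--Adian theory aimed at odd $n\geq101$. To our knowledge a complete proof of that bound has not appeared, and we do not reach it.

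Here we prove infiniteness for odd $n\geq315$. The plan comes from \cite{ART}. From that paper we take the induction on nesting depth, the triangle and splicing hypotheses, the turns and their stable families, the use of an aperiodic sequence of thresholds to choose winner sides, and the shape of the passage to the limit. We use none of its results, however. Apart from elementary facts about free groups, our only external tools are the theorems of Fine--Wilf and Thue.

The argument differs from \cite{ART} in three ways.

First, we attach to each vertex of the Cayley graph a position on each periodic line. A turn shifts one such position by exactly $n$, so errors do not accumulate when several turns are made. This point of view is suggested by the theory of projection complexes \cite{BBFS}.

Second, certification sequences are replaced by a recursion with the three thresholds $n/2$ and $n/2\pm\eps$, where $\eps$ bounds the effect of a turn on a neighbour. In \cite{ART} the thresholds have to lie far above $n/2$. Centring them is what allows the condition $n>24\tau+24$.

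Third, the auxiliary group of \cite{ART} is replaced by a confluence argument in the style of Newman \cite{Ne}. It rests on one descent estimate, which also handles powers. A descent performed in many periods at once appears in \cite{JR} as well.

To bound the powers in the middle of a triangle we count how often a fixed periodic subword fits into a few consecutive pieces, as is done in \cite{ART,MMS}. Our count allows $\tau=12.1$, and $24\tau+24=314.4$.

\section{The set-up}

Let $F$ be the free group of rank $m\geq2$, whose elements we regard as reduced words.

\begin{theorem}\label{main}
Let $m\geq2$ and let $n\geq315$ be odd. Then $B(m,n)$ is infinite. More precisely, distinct cube-free reduced words represent distinct elements of $B(m,n)$.
\end{theorem}

We fix an odd $n\geq315$ and the real constants
\begin{gather*}
\tau=12.1,\qquad \kappa=\tau+2,\qquad \eps=\tau+\kappa=2\tau+2,\\
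K=\kappa+2\eps=3\eps-\tau,\qquad \lambda=\tfrac n2+2\eps .
\end{gather*}
Thus
\begin{equation}\label{eq:n}
n>12\eps,\qquad\text{equivalently}\qquad \lambda+\eps<n-3\eps .
\end{equation}

A word is \emph{primitive} if it is non-empty, cyclically reduced and not a proper power. Such a word is never a cyclic shift of its inverse. We use two classical facts.
\begin{itemize}
\item (Fine--Wilf \cite{FW}.) If $a,b$ are primitive and a power of $a$ and a power of $b$ share a subword of length at least $|a|+|b|$, then $b$ is a cyclic shift of $a$.
\item (Thue \cite{Th}.) There is an infinite square-free word on three letters, and an infinite cube-free word on two letters.
\end{itemize}

In the Cayley graph of a quotient of $F$, a path is given by its initial vertex and its label. The group acts on the left and preserves labels.

\section{The list of induction hypotheses}

Let $G$ be a quotient of $F$. A \emph{canonical form} on $G$ is a map $\can\colon G\to F$ such that $\can(g)$ represents $g$ and $\can(g\inv)=\can(g)\inv$. In particular $\can(1)$ is empty. The values of $\can$ are the \emph{canonical words}. The \emph{canonical path} $[x,y]$ is the path from $x$ labelled $\can(x\inv y)$.

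A \emph{period} is a primitive word all of whose powers are subwords of canonical words. The set $\Per$ of periods is closed under cyclic shifts and inversion. A \emph{block} is a subword of length at least $\tau|a|$ of a power of a period $a$. A word or path is \emph{free} if it contains no block.

We shall construct quotients $F=G_0\to G_1\to\cdots$ with canonical forms $\can_r$ satisfying the following hypotheses.

\begin{enumerate}
\item[IH 1.] (Triangles.) For all $x,y,z$ we have $[x,z]=PDQ$, where $P$ is a prefix of $[x,y]$, $Q$ is a suffix of $[y,z]$, and $D$ is free.
\item[IH 2.] (Splicing.) If $p\sigma q$ and $p'\sigma q'$ are canonical words and $\sigma$ is a block, then $p\sigma q'$ is canonical.
\item[IH 3.] (Powers.) If $g^n\neq1$, then $g$ is conjugate to a positive power of a period.
\item[IH 4.] Every cube-free reduced word is canonical.
\end{enumerate}

\section{The induction}

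\subsection{Induction basis}
For $G_0=F$ let $\can_0$ be the identity. Every primitive word is a period, and IH~1--4 hold with $D$ empty.

Until the end of Section~\ref{sec:powers} we assume that $G=G_{r-1}$ and $\can=\can_{r-1}$ satisfy IH~1--4. The objects of rank $r$ will carry a prime.

\subsection{Lines and projections}
A \emph{line} is a two-sided infinite path labelled $\cdots aaa\cdots$ with $a\in\Per$, taken up to reparametrisation and reversal. Its finite subpaths, in either direction, are its \emph{segments}. The \emph{measure} of a segment is its length divided by $|a|$.

An oriented line $Y$ has a forward end $Y^+$ and a backward end $Y^-$. We measure positions on $Y$ in periods, with copies of $a$ starting at the integers, and write $Y(c)$ and $Y[c,c']$ for vertices and segments. A conjugate of $a$ shifts $Y$ forwards by $1$. We denote its $n$-th power by $\rho_Y$.

Take a canonical word $pa^{14}q$. Splicing it repeatedly with itself shows that $pa^jq$ is canonical for all $j\geq14$. Hence $a$ has infinite order, and a segment of measure at least $1$ has a unique position and direction on $Y$. Put $u_i=Y(i)p\inv$ and $v_j=Y(j)q$. For $j-i\geq14$ the path $[u_i,v_j]$ contains $Y[i,j]$. We say that $u_i$ for $i\ll0$ and $v_j$ for $j\gg0$ are \emph{far} towards $Y^-$ and $Y^+$.

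\begin{lemma}\label{lem:rays}
Let $Y$ be an oriented line and let $x,y$ be vertices.
\begin{enumerate}
\item The paths $[x,v_j]$ converge to an infinite path $[x,Y^+)$ which ends with a forward ray of $Y$. A canonical path from $x$ containing a forward block of $Y$ agrees with $[x,Y^+)$ up to the end of that block.
\end{enumerate}
Let $s_Y(x)$ be the position at which this ray begins. Reversing $Y$ gives $[x,Y^-)$. Its inverse $(Y^-,x]$ leaves $Y$ at a position $t_Y(x)$.
\begin{enumerate}
\item[(2)] The path $[x,y]$ contains a forward block of $Y$ if and only if $t_Y(y)-s_Y(x)\geq\tau$. It then follows $[x,Y^+)$ up to $Y(t_Y(y))$, and it follows $(Y^-,y]$ from $Y(s_Y(x))$ on.
\item[(3)] We have $|s_Y(x)-t_Y(x)|<\tau$. No canonical path contains blocks of $Y$ in both directions.
\item[(4)] The path $[x,Y^-)$ consists of a prefix of $[x,Y^+)$ containing no forward block of $Y$, then a free path, and then its final ray along $Y$.
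\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that some canonical path from $x$ contains a forward block of $Y$. Splice it with $[u_i,v_j]$. We see that for large $j$ the path $[x,v_j]$ follows it to the end of the block and then follows $Y$ to $Y(j)$. So (1) holds as soon as one such path exists.

Apply IH~1 to $[u_i,v_j]$ with third vertex $x$ and $j-i\geq40$. The prefix or the suffix contains a block of $Y$. Reversing $Y$ if necessary, we may assume that the prefix does. Then $(Y^-,x]$ exists. For $i\ll0\ll j$ the path $[u_i,x]$ leaves $Y$ at $t_Y(x)$, so the suffix given by IH~1 contains $Y[c,j]$ for some $c<t_Y(x)+\tau$. Hence $[x,Y^+)$ exists too, and $s_Y(x)<t_Y(x)+\tau$.

If $[x,y]$ contains a forward block, (1) applied at both endpoints gives the inequality and the description in (2). Conversely, if the inequality holds, we splice $[x,Y^+)$ and $(Y^-,y]$ along $Y[s_Y(x),t_Y(y)]$. Since $[x,x]$ is empty, (2) gives $t_Y(x)-s_Y(x)<\tau$. Blocks in both directions would give $t_Y(y)-s_Y(x)+t_Y(x)-s_Y(y)\geq2\tau$, which is impossible. Finally, (4) is IH~1 for $[x,u_i]$ with third vertex $v_j$, where $j\gg -i\gg0$, combined with (3).
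\end{proof}

We define the \emph{projection} $\pi_Y(x)=\frac12(s_Y(x)+t_Y(x))$ and put
\[
\Delta_Y(x,y)=\pi_Y(y)-\pi_Y(x).
\]
This is additive along sequences of vertices, and $\pi_Y(\rho_Yy)=\pi_Y(y)+n$. By Lemma~\ref{lem:rays}(3),
\begin{equation}\label{eq:delta}
|t_Y(y)-s_Y(x)-\Delta_Y(x,y)|<\tau .
\end{equation}

\subsection{Relators and their common parts}
Let $\Rel$ be the set of $a\in\Per$ with the following property: if $b\in\Per$, and a power of $a$ and a power of $b$ share a subword of length at least $\kappa|b|$, then $b$ is a cyclic shift of $a$. Lines with period in $\Rel$ are \emph{relator lines}. We put
\[
N=\langle\langle\, a^n: a\in\Rel\,\rangle\rangle\leq G,\qquad G_r=G'=G/N .
\]
The group $N$ is generated by the elements $\rho_Y$ for oriented relator lines $Y$. A segment of a relator line is \emph{long} if its measure is at least $\kappa$.

\begin{lemma}\label{lem:common}
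\begin{enumerate}
\item A common segment of two distinct relator lines has measure less than $\kappa$ on each of them.
\item Let $M$ be a line with period $a\notin\Rel$. A segment of $M$ lying on a relator line with period $b$ has length less than $|a|+|b|$.
\item Such a line $M$ contains a long segment of a relator line.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the definition and (2) from Fine--Wilf. For (3) use induction on $|a|$. There is a period $b$, not a cyclic shift of $a$, such that $M$ contains a subword $w$ of a power of $b$ with $|w|\geq\kappa|b|$. By Fine--Wilf, $(\kappa-1)|b|<|a|$. If $b\notin\Rel$, the powers of $b$ contain a long segment by induction, and its length is less than $2|b|$. So $w$ contains a copy of it.
\end{proof}

An \emph{occurrence} in a path is a maximal long segment. It is \emph{heavy} if its measure is at least $K$. By Lemma~\ref{lem:rays} a relator line occurs at most once in a canonical path, so we name an occurrence by its line. No occurrence contains another. Hence occurrences are ordered in the same way by their initial and by their terminal vertices. By \eqref{eq:delta} the following facts hold for $[x,y]$, and we use them without comment.
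\begin{itemize}
\item If $Y$ occurs, its measure differs from $|\Delta_Y(x,y)|$ by less than $\tau$, and its direction is the sign of $\Delta_Y(x,y)$.
\item If $|\Delta_Y(x,y)|\geq\eps$, then $Y$ occurs. If $|\Delta_Y(x,y)|\geq3\eps$, then $Y$ is heavy.
\end{itemize}

\begin{lemma}\label{lem:bridge}
Let $Y\neq Z$ be relator lines which occur in a common canonical path. For all orientations of $Y$ and $Z$ there is a two-sided infinite path $(Y^-,Z^+)$ which begins with a ray of $Y$ and ends with a ray of $Z$. It is the limit of $[u,v]$ for $u,v$ far towards $Y^-,Z^+$. Hence $s_Y(v)$, $t_Y(v)$ and $\pi_Y(v)$ are constant for $v$ far towards $Z^+$. Replacing $Z^+$ by $Z^-$ changes each of them by less than $\eps$.
\end{lemma}

We call these paths \emph{bridges}, and write $s_Y(Z^+)$, $t_Y(Z^+)$, $\pi_Y(Z^+)$ for the constants. In general, an end used as an endpoint stands for a vertex sufficiently far towards it.

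\begin{proof}
We may assume that $Y$ occurs before $Z$. For the orientations given by the path, splice at the two occurrences.

Now suppose that $(Y^-,Z^+)$ exists, and let $u$ be far towards $Y^-$. By Lemma~\ref{lem:rays}(4), the path $[u,Z^+)$ consists of a prefix of $[u,Z^-)$, a free path and a ray of $Z$. The occurrence of $Y$ meets the last two pieces in measure less than $\tau+\kappa$. So $[u,Z^-)$ follows $Y$ beyond the position $t_Y(Z^+)-\eps$. Thus $(Y^-,Z^-)$ exists and $t_Y(Z^-)>t_Y(Z^+)-\eps$. The remaining assertions follow by symmetry.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $Y_1,\dots,Y_k$ be oriented relator lines such that consecutive ones are distinct and joined by bridges. Write $Y_0^-=x$ and $Y_{k+1}^+=y$, and put
\[
s_i=s_{Y_i}(Y_{i-1}^-),\qquad t_i=t_{Y_i}(Y_{i+1}^+).
\]
The lines occur forwards in $[x,y]$ in this order if and only if $t_i-s_i\geq\kappa$ for all $i$. In that case the occurrence of $Y_i$ is $Y_i[s_i,t_i]$, and $[x,y]$ follows the bridge from $Y_i(s_i)$ to $Y_{i+1}(t_{i+1})$.
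\end{lemma}

\begin{proof}
Suppose the lines occur. By splicing, the path follows each bridge from the beginning of one occurrence to the end of the next. Neither occurrence contains the other, so the path leaves $Y_i$ and enters $Y_{i+1}$ where the bridge does.

Conversely, suppose inductively that $[x,Y_i^+)$ enters $Y_i$ at $s_i$. Splice it with the bridge $(Y_i^-,Y_{i+1}^+)$ along $Y_i[s_i,t_i]$. This long segment does not lie on $Y_{i+1}$. Hence the resulting path $[x,Y_{i+1}^+)$ enters $Y_{i+1}$ at $s_{i+1}$. At the last step splice with $(Y_k^-,y]$.
\end{proof}

\subsection{Turns}
Let $Y_1,\dots,Y_k$ be some of the occurrences in $[x,y]$, in order and oriented along the path. For $S=\{i_1<\dots<i_l\}\subseteq\{1,\dots,k\}$ put
\[
y_S=\rho_{Y_{i_1}}\inv\cdots\rho_{Y_{i_l}}\inv\, y,\qquad Y_j^S=\Big(\prod_{i\in S,\ i<j}\rho_{Y_i}\inv\Big)Y_j ,
\]
with the product taken in increasing order. We say that $y_S$ arises from $y$ by \emph{turning} the occurrences indexed by $S$.

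Choose an end $\xi$ of $Y_{i-1}$ and an end $\eta$ of $Y_{i+1}$, with $\xi=x$ if $i=1$ and $\eta=y$ if $i=k$. The two \emph{sides} of $Y_i$ for this choice are the numbers
\[
t_{Y_i}(\eta)-s_{Y_i}(\xi)\qquad\text{and}\qquad n+t_{Y_i}(\xi)-s_{Y_i}(\eta).
\]

\begin{definition}
The sequence $Y_1,\dots,Y_k$ is a \emph{frame} if for every $i$ there is a choice of $\xi,\eta$ for which both sides of $Y_i$ are at least $K$. The $Y_i$ are its \emph{members}. The vertices $y_S$, and also the paths $[x,y_S]$, are its \emph{states}.
\end{definition}

By Lemma~\ref{lem:bridge}, both sides of a member exceed $K-2\eps=\kappa$ for \emph{every} choice of $\xi,\eta$.

\begin{lemma}\label{lem:frame}
Let $Y_1,\dots,Y_k$ be a frame of $[x,y]$.
\begin{enumerate}
\item The lines $Y_i^S$ occur in order in $[x,y_S]$, backwards exactly when $i\in S$. They form a frame with the same states. On $Y_i^S$, the vertex $x$ has the same values of $s,t,\pi$ as the end of $Y_{i-1}^S$ from which the path comes. Likewise $y_S$ has the same values as the end of $Y_{i+1}^S$ towards which the path heads.
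\item Suppose a further line $Z$ occurs forwards in all four bridges from a member $U$ to the next member $V$. Then on $U$ both ends of $V$ have the same values of $s,t,\pi$ as $Z^+$, and symmetrically on $V$. The corresponding translate of $Z$ occurs in every state.
\item A non-member $Z$ which is heavy in some state satisfies the hypothesis of \textup{(2)}. Its measures in two states differ by less than $2\eps$. If moreover $|\Delta_Z|\leq n-3\eps$ in a state in which $Z$ is heavy, then adding $Z$ gives a frame whose states include the old ones.
\end{enumerate}
Before the first member and after the last, the endpoints of the path replace $U$ and $V$.
\end{lemma}

\begin{proof}
(1) The pair $Y_i^S,Y_{i+1}^S$ is a translate of the pair $Y_i,Y_{i+1}$. Seen from $Y_i^S$, the preceding line is in its old position. The following line is in its old position if $i\notin S$, and is shifted back by $n$ if $i\in S$. So the differences that appear in Lemma~\ref{lem:chain} are sides, and they exceed $\kappa$ whatever the directions of the neighbours. Therefore that lemma applies to $[x,y_S]$. It also applies to the paths from either end of $Y_i^S$ to $x$ and to $y_S$, which gives the last two assertions.

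(2) Apply Lemma~\ref{lem:chain} to $U,Z,V$ in each of the four bridges. This gives the equalities. The lemma then applies in every state to the members together with $Z$.

(3) By Lemmas~\ref{lem:chain} and~\ref{lem:bridge}, the measure of $Z$ changes by less than $2\eps$ when the ends of $U$ and $V$ are changed. So it stays above $\kappa$. By (2), the old sides of $U$ and $V$ are among their sides in the enlarged sequence. These members therefore still satisfy the frame condition. As in (1), it follows that $\Delta_Z$ is computed from ends of $U$ and $V$. For these ends one side of $Z$ is its measure, which is at least $K$. By \eqref{eq:delta} the other side exceeds $n-|\Delta_Z|-\tau\geq K$.
\end{proof}

A line $Y$ is \emph{excessive} in $[x,y]$ if it is a relator line with $|\Delta_Y(x,y)|>n-3\eps$. A canonical path is \emph{moderate} if no line is excessive in it. Starting from the empty frame and applying Lemma~\ref{lem:frame}(3) repeatedly, we obtain the following.

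\begin{corollary}\label{cor:standard}
The heavy occurrences of a moderate path form a frame, its \emph{standard frame}. If a frame contains all heavy occurrences of one of its states, then in every state all non-members satisfy $|\Delta|<K+2\eps+\tau=5\eps$.
\end{corollary}

\section{Defining the canonical form of rank $r$}

\subsection{Determining winner sides}\label{sec:winner}
Choose one word from each class of $\Rel$ under cyclic shifts and inversion. This orients every relator line and fixes its positions up to an integer, in a $G$-invariant way. In Subsection~\ref{sec:winner} we use these orientations. We also fix a square-free sequence $\theta_1,\theta_2,\dots$ with values in $\{-1,0,1\}$.

A state of a frame $Y_1,\dots,Y_k$ is described by the signs $e_i\in\{+,-\}$ giving the directions in which the members occur. For $e=\pm$ put
\[
a_i^e=\pi_{Y_i}(Y_{i-1}^e),\qquad b_i^e=\pi_{Y_i}(Y_{i+1}^e),
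\]
where $a_1^\pm=\pi_{Y_1}(x)$ and $b_k^\pm=\pi_{Y_k}(y)$. All sides exceed $\kappa>\tau$. So we can shift both $b_i^\pm$ by one multiple of $n$ to make the four differences $b_i^e-a_i^{e'}$ lie in $(0,n)$, and we do so. Up to a common integer shift for each $i$, these numbers do not depend on the state used to compute them. By Lemma~\ref{lem:frame}(1), in the state $(e_i)$ we have
\begin{equation}\label{eq:state}
\Delta_{Y_i}=
\begin{cases}
b_i^{e_{i+1}}-a_i^{-e_{i-1}}&\text{if } e_i=+,\\
b_i^{e_{i+1}}-a_i^{-e_{i-1}}-n&\text{if } e_i=-.
\end{cases}
\end{equation}
By Lemma~\ref{lem:bridge}, $|a_i^+-a_i^-|<\eps$ and $|b_i^+-b_i^-|<\eps$.

\begin{definition}
Fix $i$. Define signs $f_k,f_{k-1},\dots,f_{i+1}$ in this order by
\begin{equation}\label{eq:rule}
f_j=+\quad\Longleftrightarrow\quad b_j^{f_{j+1}}-a_j^+\leq \tfrac n2+\theta_{j-i}\,\eps .
\end{equation}
The value of $f_{k+1}$ is irrelevant. The \emph{right marker} of $Y_i$ is $R_i=b_i^{f_{i+1}}$. The same procedure for the reversed path selects one of the numbers $a_i^\pm$, the \emph{left marker} $L_i$.

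The \emph{winner sign} of $Y_i$ is $+$ if $R_i-L_i<n/2$, and $-$ if $R_i-L_i>n/2$. If $R_i-L_i=n/2$, it is $+$ exactly when the fractional part of $L_i$ is less than $1/2$. The \emph{winner state} is the state in which all members have their winner signs.
\end{definition}

This definition is $G$-invariant. Reversing the path interchanges the markers and reverses all winner signs. In the case of a tie this holds because $n$ is odd, so that exactly one of $L_i,R_i$ has fractional part less than $1/2$. This is our only use of the parity of $n$. By \eqref{eq:state},
\begin{equation}\label{eq:lambda}
|\Delta_{Y_i}|<\lambda\quad\text{in every state in which $Y_i$ has its winner sign.}
\end{equation}

For a moderate path $[x,y]$, let $\win(x,y)$ be the winner state of its standard frame. It lies in $Ny$. By \eqref{eq:lambda} and Corollary~\ref{cor:standard}, the path $[x,\win(x,y)]$ is again moderate.

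\begin{lemma}\label{lem:invariance}
Let $[x,y]$ be a moderate state of a frame.
\begin{enumerate}
\item If the frame contains all heavy occurrences of $[x,y]$, its winner state is $\win(x,y)$.
\item If $[x,y']$ is another moderate state, then $\win(x,y)=\win(x,y')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Call a member \emph{light} if it is not heavy in $[x,y]$. Such a member has $|\Delta|<3\eps$ in $[x,y]$. Its four differences are therefore all less than $5\eps$ if its sign is $+$, and all greater than $n-5\eps$ if its sign is $-$. By \eqref{eq:n} we have $5\eps<n/2-\eps$. So every recursion \eqref{eq:rule}, in either direction, gives a light member the direction it has in $[x,y]$. Its winner sign does the same.

Let $Y_i$ be a heavy member, and let $Y_j$ be the first light member after it, with sign $e$. Then $R_i$ is computed from $Y_i,\dots,Y_{j-1}$, starting with the value $b_{j-1}^e$. Now pass to the standard frame. The light members are never turned there, and Lemma~\ref{lem:chain} shows that both values $b_{j-1}^\pm$ become equal to the old $b_{j-1}^e$. The other numbers used for $R_i$ are unchanged, and so are the indices of the thresholds. Thus $R_i$ is the same in both frames. This is also clear if no light member follows $Y_i$. The same holds for $L_i$, so the winner states coincide.

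(2) By Lemma~\ref{lem:frame}(3) we may add to the frame all heavy occurrences of $[x,y]$ and of $[x,y']$. Now apply (1) twice.
\end{proof}

The square-free sequence prevents the recursion from passing through a periodic stretch.

\begin{lemma}\label{lem:periodic}
Let $q\geq1$ and suppose that some $g\in G$ maps the member $Y_l$ to the member $Y_{l+q}$ for $j\leq l\leq j+q+1$. Then for $i\leq j$ the marker $R_i$ depends only on $Y_i,\dots,Y_{j+2q+1}$. Hence the winner signs of $Y_1,\dots,Y_j$ depend only on $x$ and $Y_1,\dots,Y_{j+2q+1}$.
\end{lemma}

\begin{proof}
Call $l$ \emph{sensitive} if the right-hand side of \eqref{eq:rule} at the index $l$ depends on $f_{l+1}$. Then the threshold separates the two numbers $b_l^\pm-a_l^+$. They differ by less than $\eps$, so they determine $\theta_{l-i}$. For $j<l\leq j+q$ these two numbers are the same at $l$ and at $l+q$. If all of $j+1,\dots,j+2q$ were sensitive, the sequence $\theta$ would contain a square. So one of these indices is not sensitive, and the recursion can be started there.
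\end{proof}

\section{Canonical form of rank $r$ of arbitrary words}

For a finite path $\gamma$, let $h(\gamma)$ be the maximum of $\sum(\text{measure}-\kappa)$ over all families of edge-disjoint subpaths of $\gamma$ which are segments of relator lines. The empty family is allowed. Clearly $h(\gamma_1\gamma_2)\geq h(\gamma_1)+h(\gamma_2)$, and $h$ vanishes on free paths. By Lemma~\ref{lem:common}(1), a long segment of measure $w$ has $h=w-\kappa$. If $D$ is free, then
\begin{equation}\label{eq:h}
h(\gamma_1D\gamma_2)\leq h(\gamma_1)+h(\gamma_2)+\eps .
\end{equation}
Indeed, cutting a segment that crosses $D$ loses at most $\tau+\kappa$. If no segment crosses $D$, at most two segments have to be shortened, each by less than $\tau$. Writing $h(x,y)=h([x,y])$, we get from IH~1 that
\begin{equation}\label{eq:triangle}
h(x,z)\leq h(x,y)+h(y,z)+\eps .
\end{equation}

\begin{lemma}\label{lem:leg}
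For each oriented relator line $Y$ there is a vertex $p$ such that the part of $[p,Y^+)$ before its final ray is at most one edge followed by a free path.
\end{lemma}

We call this part a \emph{short leg}. Translating $p$ along $Y$, we can place $s_Y(p)$ in any half-open interval of length $1$. Segments of relator lines in a short leg have measure less than $\tau+1$. So attaching a short leg to either end of a path increases $h$ by at most $\tau+1=\eps/2$.

\begin{proof}
The function $s_Y$ is not constant, so there are adjacent vertices $p,p'$ with $s_Y(p)>s_Y(p')$. By IH~4 the path $[p,p']$ is an edge. Apply IH~1 to $[p,Y^+)$ with third vertex $p'$. The common suffix with $[p',Y^+)$ cannot begin before $Y(s_Y(p))$.
\end{proof}

\begin{lemma}[Descent]\label{lem:descent}
Let $y'$ arise from $y$ by turning $k$ occurrences of $[x,y]$, each of measure greater than $n-3\eps-\tau$. Then
\[
h(x,y')\leq h(x,y)-k(n-12\eps).
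\]
\end{lemma}

\begin{proof}
Let the occurrences be $Y_i[\alpha_i,\beta_i]$ for $1\leq i\leq k$, in order. Choose a vertex $p_i$ with a short leg to $Y_i^+$ such that $c_i=s_{Y_i}(p_i)$ satisfies
\[
c_i\leq\min(\beta_i-n,\ \alpha_i-\tau)-\kappa<c_i+1 .
\]
Then $c_i-\alpha_i>-4\eps-1$ and $\alpha_i+\tau<c_i+n\leq\beta_i-\kappa$. Put $q_i=\rho_{Y_i}p_i$, $q_0=x$ and $p_{k+1}=y$. Translates of the paths $[q_i,p_{i+1}]$ join $x$ to $y'$. By \eqref{eq:triangle},
\[
h(x,y')\leq\sum_{i=0}^k h(q_i,p_{i+1})+k\eps .
\]
Delete from $[x,y]$, for each $i$, the segment of $Y_i$ from the last vertex before position $\alpha_i+\tau$ to position $c_i+n$. Let $\gamma_0,\dots,\gamma_k$ be the remaining subpaths. Then
\[
h(x,y)\geq\sum_{i=0}^k h(\gamma_i)+\sum_{i=1}^k(c_i+n-\alpha_i-\tau-\kappa).
\]

For $i\geq1$ the path $[q_i,y]$ consists of a short leg followed by the part of $[x,y]$ after $Y_i(c_i+n)$. That part begins with a long segment of $Y_i$. So for $i<k$ it contains the whole occurrence of $Y=Y_{i+1}$, and $s_Y(q_i)=\alpha_{i+1}$. The last equality also holds for $i=0$. Hence $|t_Y(q_i)-\alpha_{i+1}|<\tau$. By Lemma~\ref{lem:rays}(2) and (4), the path $[q_i,p_{i+1}]$ consists of
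\begin{itemize}
\item a prefix of the path formed by a short leg (absent if $i=0$) and $\gamma_i$;
\item a free path;
\item a backward segment of $Y$ whose measure lies between $\kappa$ and $\alpha_{i+1}+\tau-c_{i+1}$;
\item a reversed short leg.
\end{itemize}
The last path $[q_k,y]$ is a short leg followed by $\gamma_k$. There are $2k$ short legs in all, so \eqref{eq:h} gives
\[
h(x,y')\leq\sum_{i=0}^k h(\gamma_i)+\sum_{i=1}^k(3\eps+\alpha_i+\tau-c_i-\kappa).
\]
The $i$-th turn therefore saves at least
\[
n+2(c_i-\alpha_i)-2\tau-3\eps>n-11\eps-2\tau-2=n-12\eps. \qedhere
\]
\end{proof}

\begin{proposition}\label{prop:unique}
For all vertices $x,y_0$ there is $y\in Ny_0$ such that $[x,y]$ is moderate. The vertex $\win(x,y)$ does not depend on the choice of $y$.
\end{proposition}

\begin{proof}
Fix $x$ and write $h(y)=h(x,y)$. A \emph{reduction} of $y$ is the turn of one excessive line. It lowers $h$ by at least $n-12\eps>0$, which proves existence. Define $\Phi(y)=\win(x,y)$ if $[x,y]$ is moderate. Otherwise define $\Phi(y)=\Phi(y_1)$, where $y_1$ is the reduction at the first excessive line.

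It suffices to prove $\Phi(y)=\Phi(y')$ whenever $y'=\rho_Z\inv y$ for an oriented relator line $Z$. We call such $y,y'$ \emph{adjacent}. We use induction on the integer part of $H/(n-12\eps)$, where $H=\max(h(y),h(y'))$.

First, every reduction of a vertex $z$ with $h(z)\leq H$ preserves $\Phi$. To see this, let $z_1$ be the reduction used to define $\Phi(z)$, let $z_2$ be another one, and let $z_{12}$ be the result of turning both lines. Then $z_{12}$ is adjacent to $z_1$ and to $z_2$. By Lemma~\ref{lem:descent} the induction hypothesis applies to both pairs. So $\Phi(z)=\Phi(z_1)=\Phi(z_{12})=\Phi(z_2)$.

We may therefore assume that neither of $y,y'$ is a reduction of the other. Then $3\eps\leq\Delta_Z(x,y)\leq n-3\eps$. So $Z$ alone is a frame, with states $y$ and $y'$. By Lemma~\ref{lem:frame}(3), each heavy occurrence $U\neq Z$ of $[x,y]$ has a counterpart in $[x,y']$.

If some $U$ and its counterpart are both excessive, reduce both vertices there. The results are adjacent and have smaller $h$, and we are done.

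Otherwise every heavy occurrence of $[x,y]$ can be added to the frame. Indeed, if it is excessive in $[x,y]$, then it is heavy and not excessive in $[x,y']$. In the enlarged frame no non-member is excessive in any state, by Corollary~\ref{cor:standard}. Hence reductions lead from states to states. So $y$ and $y'$ reduce to moderate states of one frame, and Lemma~\ref{lem:invariance}(2) applies.
\end{proof}

\begin{definition}
A path $[x,y]$ is \emph{winning} if it is moderate and $\win(x,y)=y$. By Proposition~\ref{prop:unique}, each coset $Ny_0$ contains exactly one $y$ for which $[x,y]$ is winning. For $g\in G'$ let $\can_r(g)=\can'(g)$ be the label of the winning path from $1$ into the coset $g$.
\end{definition}

The reverse of a winning path is winning, so $\can'$ is a canonical form on $G'$. Let $\Per'$ be its set of periods.

\begin{corollary}\label{cor:winning}
\begin{enumerate}
\item In a winning path, $|\Delta_Y|<\lambda$ for all relator lines $Y$. In any state of any frame of a winning path, this bound holds for all relator lines other than the turned members.
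\item A canonical path without heavy occurrences is winning. In particular, IH~4 holds in rank $r$.
\item $\Per'\subseteq\Per\setminus\Rel$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), add all heavy occurrences of the winning path to the frame. Then use Lemma~\ref{lem:invariance}(1), \eqref{eq:lambda} and Corollary~\ref{cor:standard}. In (2) the standard frame is empty. Part (3) holds because winning paths are canonical and their occurrences have bounded measure.
\end{proof}

\section{Power subwords in canonical words of rank $r$}\label{sec:powers}

In this section $M$ is a line with period $a\in\Per\setminus\Rel$. We also write $a$ for the shift of $M$ by one period. By Corollary~\ref{cor:winning}(3), every block of rank $r$ is a segment of measure at least $\tau$ of such a line. The words ``block'' and ``free'' otherwise still refer to rank $r-1$.

A path is \emph{thin} if it is a segment of a relator line or contains no long segment. Empty paths are both thin and free.

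\begin{lemma}\label{lem:count}
If a segment of $M$ has the form $T_1D_1T_2\cdots D_{k-1}T_k$, with all $T_i$ thin and all $D_i$ free, then its measure is less than $2k+1/13$. In particular, for $k\leq6$ it is less than $\tau$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:common}, $M$ contains an occurrence of a relator line. Let $b$ be the period of that line, and put $\beta=|b|/|a|$. Measured in periods of $M$, the occurrence has length at least $\kappa\beta$ and less than $1+\beta$. So $\beta<1/(\kappa-1)<1/13$. Shift the positions on $M$ so that the translates of this occurrence begin at the integers and the given segment begins in $(-1,0]$.

A thin subpath cannot properly contain an occurrence. So if it begins at or before the integer $j$, it ends before $j+1+\beta$. A free subpath beginning at or before $j+\beta$ ends before $j+1$. Otherwise it would share with the $j$-th occurrence a segment of measure at least $\min(\kappa-1,\,1/\beta-1)>\tau$. By induction, $T_k$ ends before $2k-1+\beta$.
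\end{proof}

\begin{lemma}\label{lem:heavy}
Suppose that $M$ has $q\geq1$ heavy occurrences up to the shift $a$. Let a moderate path contain a segment $\sigma$ of $M$ of measure at least $\tau$. Then the heavy occurrences lying strictly inside $\sigma$ are consecutive members $Y_1,\dots,Y_p$ of the standard frame, with $p\geq11q$ and $Y_{j+q}=aY_j$.
\end{lemma}

\begin{proof}
They are exactly the heavy occurrences of $M$ strictly inside $\sigma$. By Lemma~\ref{lem:common}(2), each has length less than $1+1/(K-1)<\tau-11$ periods of $M$. So each has at least $11$ translates strictly inside $\sigma$.
\end{proof}

If $M$ has no heavy occurrence, we use other long segments to stop the recursion. Let $\gamma$ be a moderate path, and orient all lines along it. Let $B\subseteq\gamma$ be a long segment of a line $Z$ which shares no edge with a heavy occurrence. Let $U$ be the last heavy occurrence before $B$, and $V$ the first one after $B$. We call $B$ \emph{left protected} if $U$ does not exist or $(U^+,Z^+)$ contains $B$. We call it \emph{right protected} if $V$ does not exist or $(Z^-,V^-)$ contains $B$. It is \emph{protected} if it is both.

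\begin{lemma}\label{lem:protect}
\begin{enumerate}
\item Each heavy occurrence $U$ of $\gamma$ is directly followed by a free subpath such that all long segments between this subpath and the next heavy occurrence are left protected. The symmetric statement also holds.
\item If $M$ has no heavy occurrence, every segment $\sigma\subseteq\gamma$ of $M$ has the form $TD\sigma_0D'T'$ with $T,T'$ thin and $D,D'$ free. Here $\sigma_0$ shares no edge with a heavy occurrence, and all its long segments are protected.
\item Let $\gamma$ be winning and let $\delta=[x,y]$ be moderate, with the same initial vertex. Suppose that a long segment $B$ in a common prefix is protected in both. Then in $\delta$ no member before $B$ is turned in the winner state, and $[x,\win(x,y)]$ agrees with $\gamma$ up to the end of $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $V$ be the next heavy occurrence; if there is none, use the terminal vertex of $\gamma$ instead of $V^+$. By Lemma~\ref{lem:rays}(4), read backwards, $(U^-,V^+)$ consists of its ray along $U$, a free path, and a suffix of $(U^+,V^+)$. A forward long segment of $Z$ in that suffix lies in $(U^+,Z^+)$ by Lemma~\ref{lem:rays}(1).

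(2) No heavy occurrence lies strictly inside $\sigma$. Let $U$ be the last one which begins at or before the beginning of $\sigma$, and let $U'$ be the next one. Take $T=U\cap\sigma$, take for $T'$ the remaining part of $\sigma$ in $U'$, and apply (1).

(3) The heavy occurrences before $B$ end inside the common prefix, so they are the same in both paths. Let $U$ be the last of them. In either path, splicing along $B$ shows that all four bridges from $U$ to the next member contain $B$. By Lemma~\ref{lem:frame}(2), in both frames the two values $b^\pm$ of $U$ equal $\pi_U(Z^+)$. So $U$ and all earlier members have the same markers in both frames, and none of them is turned. The winner state of $\delta$ therefore contains $B$. If $U$ does not exist, the same follows with $x$ in its place. Lemma~\ref{lem:rays}(1) completes the proof.
\end{proof}

\begin{proposition}\label{prop:IH2}
IH~2 holds in rank $r$.
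\end{proposition}

\begin{proof}
Let $\gamma=P\sigma Q$ and $\gamma'=P'\sigma Q'$ be winning paths through a segment $\sigma$ of $M$ of measure at least $\tau$. By IH~2, the path $\delta=P\sigma Q'$ is canonical in rank $r-1$. No occurrence contains $\sigma$, by Lemma~\ref{lem:count}. So each occurrence of $\delta$ is an occurrence of $\gamma$ or of $\gamma'$, and it has $|\Delta|<\lambda+2\tau$. By \eqref{eq:n}, $\delta$ is moderate. We show that its winner state turns no member.

Suppose that $M$ has heavy occurrences, and take $Y_1,\dots,Y_p$ from Lemma~\ref{lem:heavy}. By Lemma~\ref{lem:periodic}, all members of $\delta$ up to $Y_{p-2q-1}$ have the same winner signs as in $\gamma$. Symmetrically, all members from $Y_{2q+2}$ on have the same winner signs as in $\gamma'$. As $p\geq4q+2$, this covers all members.

Otherwise apply Lemma~\ref{lem:protect}(2) to $\sigma$ in each of $\gamma,\gamma',\delta$, and intersect the three subpaths $\sigma_0$. At each end of $\sigma$ we have removed one thin and one free path. By Lemma~\ref{lem:count} with $k=3$, the intersection contains a long segment $B$, which is protected in all three paths. Lemma~\ref{lem:protect}(3) for $\gamma$ deals with the members before $B$. The same lemma for the reverse of $\gamma'$ deals with those after $B$.
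\end{proof}

\subsection{Multiplication and canonical triangles}
We first lift a triangle of $G'$ so that one side is winning and the other two are moderate.

\begin{lemma}\label{lem:lift}
Let $\gamma=[x,z]$ be winning and let $y_0$ be a vertex. There are $y,y'\in Ny_0$ such that $[x,y]$ and $[y',z]$ are moderate and
\[
\gamma=PDQ\qquad\text{or}\qquad\gamma=PDWD'Q .
\]
Here $P$ is a prefix of $[x,y]$, $Q$ is a suffix of $[y',z]$, the paths $D,D'$ are free, and $W$ is a heavy occurrence.
\end{lemma}

\begin{proof}
We may assume that $[x,y_0]$ is winning. Consider all frames of $[x,y_0]$ and those of their states $y$ which satisfy one of the following conditions:
\begin{itemize}
\item no member is turned;
\item the last turned member $V$ occurs in $\gamma$ in the same direction as in $[x,y]$, and $|\Delta_V(x,y)|\leq n-3\eps$.
\end{itemize}
Choose one for which $V$ corresponds to the latest possible occurrence of $[x,y_0]$. The first alternative counts as the earliest.

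The paths $\gamma$ and $[x,y]$ agree up to a long segment of $V$. So every occurrence $U$ of $[x,y]$ before $V$ is also an occurrence of $\gamma$, with the same endpoints. Then $|\pi_U(y)-\pi_U(z)|<\tau$, and $|\Delta_U(x,y)|<\lambda+\tau$. All lines other than turned members have $|\Delta|<\lambda$ by Corollary~\ref{cor:winning}(1). Thus $[x,y]$ is moderate. If $[y,z]$ is moderate too, we take $y'=y$ and use IH~1.

Otherwise there is an oriented relator line $W$ with $\Delta_W(z,y)>n-3\eps$. Put
\[
\alpha=\Delta_W(z,x),\qquad \beta=\Delta_W(x,y),\qquad\text{so that}\quad \alpha+\beta>n-3\eps .
\]
Since $\alpha<\lambda$, we get $\beta>\eps$ from \eqref{eq:n}. So $W$ occurs forwards in $[x,y]$. Since $\beta\leq n-3\eps$, we get $\alpha>0$. So $W$ does not occur forwards in $\gamma$, and it comes after all turned members. Therefore $\beta<\lambda$ and $\alpha>\eps$, and $W$ occurs backwards in $\gamma$.

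If $\beta\geq3\eps$, we could add $W$ to the frame if necessary and turn it, contradicting the choice of $y$. Hence $\beta<3\eps$ and $\alpha>n-6\eps$. In particular $W$ is heavy in $\gamma$. Put $\rho=\rho_W$. We have
\[
\eps<n-\lambda-3\eps<\Delta_W(y,\rho z)=n-\alpha-\beta<3\eps .
\]
So the projections of $x,y,\rho z,\rho x$ to $W$ increase in steps greater than $\eps$. Consequently $W$ occurs forwards in the path from any of these four vertices to any later one.

We claim that $[y,\rho z]$ is moderate. Let $U\neq W$ be a heavy occurrence in it, and suppose first that $U$ precedes $W$. Then $U$ is heavy in $[y,W^+)$. By Lemmas~\ref{lem:bridge} and~\ref{lem:chain} it occurs in $[y,W^-)$, and hence in $[x,y]$ after $W$. In particular $|\Delta_U(x,y)|<\lambda$. Now an occurrence of $[x,\rho z]$ before $W$ is an occurrence of $[x,y]$ before $W$. An occurrence of $[x,\rho z]$ after $W$ is an occurrence of $[y,\rho z]$ after $W$. Neither is possible for $U$, because a line occurs only once in a path. So $|\Delta_U(x,\rho z)|<\eps$, which gives
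\[
|\Delta_U(y,\rho z)|<\lambda+\eps<n-3\eps .
\]
If $U$ follows $W$, we reverse $W$ and argue in the same way with $(\rho x,\rho z,y)$ in place of $(x,y,\rho z)$. Here we use that $\rho\gamma$ is winning. This proves the claim.

Put $y'=\rho\inv y$. Then $[y',z]$ is moderate. The line $W$ occurs forwards in both $[x,y]$ and $[y',z]$, and backwards in $\gamma$. Lemma~\ref{lem:rays}(4), applied at $x$ and at $z$, gives $\gamma=PDWD'Q$.
\end{proof}

\begin{proposition}\label{prop:IH1}
IH~1 holds in rank $r$.
\end{proposition}

\begin{proof}
We keep the notation of Lemma~\ref{lem:lift}. Let $\sigma\subseteq\gamma$ be a segment of $M$ of measure at least $\tau$. It suffices to show that $\sigma$ shares an edge with one of two paths: the common prefix of $\gamma$ and the winning path from $x$ into $Ny_0$, or the common suffix of $\gamma$ and the winning path from $Ny_0$ to $z$. Put $\delta=[x,y]$.

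\emph{Case 1: $M$ has heavy occurrences.} Take $Y_1,\dots,Y_p$ from Lemma~\ref{lem:heavy}. Call $Y_j$ \emph{central} if it neither ends before the end of $P$ nor begins after the beginning of $Q$. A heavy occurrence cannot be covered by two other occurrences and a free path, since $2\kappa+\tau<K$. So if $\gamma=PDQ$, at most two of the $Y_j$ are central. If $\gamma=PDWD'Q$, at most one on each side of $W$ is central. In both cases at least $11q-3>4q+2$ of them are not central.

By symmetry we may assume that $Y_1,\dots,Y_{2q+2}$ end before the end of $P$. The standard frames of $\gamma$ and $\delta$ then agree up to $Y_{2q+2}$. By Lemma~\ref{lem:periodic}, the winner state of $\delta$ turns neither $Y_1$ nor any earlier member. So it agrees with $\gamma$ along a block of $Y_1$, which lies in $\sigma$.

\emph{Case 2: $M$ has no heavy occurrence.} Write $\sigma=TD_1\sigma_0D_2T'$ as in Lemma~\ref{lem:protect}(2). As $\sigma_0$ avoids $W$, we have $\sigma_0=\sigma_1D_3\sigma_2$ with $\sigma_1\subseteq P$, $\sigma_2\subseteq Q$ and $D_3$ free.

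A heavy occurrence of $\delta$ which ends before the end of $P$ is a heavy occurrence of $\gamma$. So a heavy occurrence of $\delta$ sharing an edge with $\sigma_1$ continues to the end of $\sigma_1$. By Lemma~\ref{lem:protect}(1) for $\delta$, we can write $\sigma_1=\sigma_1'D_4T_1$, where $T_1$ is thin, $D_4$ is free, and all long segments of $\sigma_1'$ are right protected in $\delta$. They are also left protected in $\delta$, because the preceding heavy occurrence is the same as in $\gamma$.

If $\sigma_1'$ contains a long segment, Lemma~\ref{lem:protect}(3) finishes the proof. So we may assume that $\sigma_1'$ is thin. Symmetrically, we may assume that $\sigma_2=T_2D_5\sigma_2'$ with $T_2,\sigma_2'$ thin and $D_5$ free. Then
\[
\sigma=T\,D_1\,\sigma_1'\,D_4\,T_1\,D_3\,T_2\,D_5\,\sigma_2'\,D_2\,T'
\]
consists of six thin paths separated by free paths. This contradicts Lemma~\ref{lem:count}.
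\end{proof}

\subsection{Canonical form of power words}

\begin{lemma}\label{lem:axis}
Suppose that all occurrences in $M$ have measure at most $n-3\eps-\tau$. Then $a$ is conjugate in $G'$ to a positive power of an element of $\Per'$. If $M$ has no heavy occurrence, then $a\in\Per'$.
\end{lemma}

\begin{proof}
Let $Z[\alpha,\beta]$ be an occurrence in $M$, oriented along $M$. Choose $x$ with a short leg to $Z^+$, and $y$ with a short leg to $Z^-$, such that $\beta-s_Z(x)$ and $t_Z(y)-\alpha$ lie in $[\kappa,\kappa+1)$. Let $j$ be large. By Lemma~\ref{lem:chain}, the path $[x,a^jy]$ consists of a short leg, a segment of $Z$, the part of $M$ between $Z$ and $a^jZ$, a segment of $a^jZ$, and a reversed short leg.

Its occurrences up to $Z$ and from $a^jZ$ on have measure less than $\tau+1+\kappa<K$. The others are the occurrences of $M$ between $Z$ and $a^jZ$. So the path is moderate. If $M$ has no heavy occurrence, it is winning for all large $j$, and $a\in\Per'$.

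Otherwise its standard frame satisfies $Y_{i+q}=aY_i$ for some $q\geq1$. Apply Lemma~\ref{lem:periodic} in both directions. Away from the two ends of the frame, the winner sign of $Y_i$ depends only on $Y_{i-2q-1},\dots,Y_{i+2q+1}$. So these signs are $q$-periodic and independent of $j$.

Fix an index $i$ in this range. In the winner state, let $w$ be the label of the subpath from the beginning of the $i$-th member to the beginning of the $(i+q)$-th member. By Lemma~\ref{lem:chain} this label repeats as long as the signs are periodic. So all powers of $w$ occur in winning paths, and $w$ is a positive power of an element of $\Per'$. Modulo $N$, the endpoints of the subpath are $v$ and $av$ for a vertex $v$ of $Y_i$. Thus $w$ is conjugate to $a$ in $G'$.
\end{proof}

For $g\in G$ put
\[
\|g\|=\lim_{j\to\infty}h(1,g^j)/j .
\]
By \eqref{eq:triangle} the limit exists, and it equals $\lim h(x,g^jy)/j$ for any $x,y$. It is invariant under conjugation, and $\|g^k\|=k\|g\|$ for $k\geq1$.

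\begin{proposition}\label{prop:IH3}
IH~3 holds in rank $r$.
\end{proposition}

\begin{proof}
Let $g'\in G'$ with $g'^{\,n}\neq1$. Choose a preimage $g\in G$ such that $\|g\|$ exceeds the infimum over all preimages by less than $n-12\eps$. By IH~3 we may assume, after conjugating, that $g=a^k$ with $a\in\Per$ and $k\geq1$. We have $a\notin\Rel$ because $g'^{\,n}\neq1$. Let $M$ be the line of $a$ through $1$.

Suppose that $M$ has an occurrence $Y$ of measure greater than $n-3\eps-\tau$. Fix $x,y$ far towards the two ends of $M$. For every $j$, the path $[x,a^jy]$ contains the occurrences $Y,aY,\dots,a^{j-1}Y$. Turning all of them replaces $a^jy$ by $(\rho_Y\inv a)^jy$. Lemma~\ref{lem:descent} now gives
\[
\|\rho_Y\inv a\|\leq\|a\|-(n-12\eps).
\]
Since $(\rho_Y\inv a)^k$ is a preimage of $g'$, this contradicts the choice of $g$. Hence Lemma~\ref{lem:axis} applies.
\end{proof}

Corollary~\ref{cor:winning}(2) and Propositions~\ref{prop:IH2}, \ref{prop:IH1} and~\ref{prop:IH3} complete the induction step.

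\section{Completion of the proof of Theorem~\ref{main}}

We now have groups $G_r$ with canonical forms $\can_r$ satisfying IH~1--4 for all $r\geq0$. Write $\Per_r$ and $\Rel_r$ for the sets $\Per$ and $\Rel$ defined from $\can_r$. By Corollary~\ref{cor:winning}(3), $\Per_{r+1}\subseteq\Per_r\setminus\Rel_r$. In particular the sets $\Rel_r$ are pairwise disjoint. By Corollary~\ref{cor:winning}(2), a word which is canonical and free in rank $r$ is canonical and free in all higher ranks. Let $G_\infty$ be the direct limit of the groups $G_r$.

\begin{lemma}\label{lem:stable}
For each $g\in F$, the word $\can_r(g)$ is free in rank $r$ for all large $r$.
\end{lemma}

\begin{proof}
We use induction on $|g|$. Suppose that $\can_r(g)$ is free, and let $c$ be a letter. By IH~1, the word $\can_r(gc)$ consists of two free words and at most one further letter. Its occurrences have measure less than $2\tau+1<K$, so it equals $\can_{r+1}(gc)$. By Lemma~\ref{lem:count} with $k=2$, it contains no block of rank $r+1$.
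\end{proof}

\begin{proposition}\label{prop:exponent}
We have $G_\infty=B(m,n)$.
\end{proposition}

\begin{proof}
All relators we have imposed are $n$-th powers. So it suffices to show that $g^n=1$ in $G_\infty$ for every $g\in F$. Suppose not. Choose $r_0$ such that $\can_r(g)$ is free for all $r\geq r_0$. By IH~3, $g$ is conjugate in $G_{r_0}$ to $a^k$ for some $a\in\Per_{r_0}$ and $k\geq1$.

Suppose that $a\in\Per_r$ for some $r\geq r_0$. Then $a\notin\Rel_r$, since otherwise $g^n=1$ in $G_{r+1}$. In $G_r$ we have $h(1,g)=0$, so \eqref{eq:triangle} gives $\|a\|\leq\|g\|\leq\eps$. Assume that the line of $a$ has a heavy occurrence. After we shorten it by one period of its relator line, its translates are edge-disjoint, by Lemma~\ref{lem:common}(2). This gives $\|a\|\geq K-1-\kappa>\eps$, a contradiction. So there is no heavy occurrence, and $a\in\Per_{r+1}$ by Lemma~\ref{lem:axis}.

Thus $a\in\Per_r\setminus\Rel_r$ for all $r\geq r_0$. By Lemma~\ref{lem:common}(2) and (3), each of these sets $\Rel_r$ contains a word shorter than $a$. The sets are pairwise disjoint and there are only finitely many such words, which is a contradiction.
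\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By IH~4, distinct cube-free reduced words are distinct canonical words in every rank. They therefore represent distinct elements of every $G_r$, and hence of $G_\infty=B(m,n)$. By Thue's theorem there are infinitely many such words.
\end{proof}

\end{document}
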